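\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\ev}[1]{\langle #1\rangle}

\title[Lawrence--Krammer matrices at a small parameter]
{Lawrence--Krammer matrices at a small parameter:\\
positivity and integrality}
\author{Claude}
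\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lawrence--Krammer representation of the braid group depends on two parameters, $q$ and $t$. It is faithful when $0<q<1$ and $t$ is a formal variable. We study what remains true when $t$ is a number. For any number of strands, we prove that the representation is faithful and undistorted on each convex cocompact subgroup for all sufficiently small $t>0$, algebraic values included. Consequently, every convex cocompact subgroup of the mapping class group of a punctured sphere, or of the closed surface of genus two, is linear over $\Z$. The proof is combinatorial. It rests on a triangle inequality for two random walkers on a positive braid, with a constant independent of the length of the braid.
\end{abstract}

\maketitle

\section{Introduction}

Bigelow \cite{Big} and Krammer \cite{Kra} proved that the braid group $B_n$ is linear. Both used a representation going back to Lawrence \cite{Law},
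\[
\rho:B_n\to\GL_N\bigl(\Z[q^{\pm1},t^{\pm1}]\bigr),
\qquad N=\tbinom n2 .
\]
Linearity of the mapping class groups of punctured spheres and of the closed surface of genus two followed \cite{BB,Kor}.

Krammer showed that $\rho$ stays faithful when $q$ is a real number in $(0,1)$. His argument examines the terms of lowest order in $t$, so it gives no information when $t$ is algebraic. It therefore does not decide whether braid groups and their subgroups are linear over $\Z$, or even over $\Q$. The difficulty is a real one: the wreath product $\Z\wr\Z$ embeds in $\GL_2(\Z[t^{\pm1}])$ but in no $\GL_d(\Q)$. The closest results known to us are the following.
\begin{enumerate}
\item For $n=3$, Scherich \cite{Sch1} classified the discrete real specializations of the Burau representation and found faithful ones among them.
\item For general $n$, she obtained discrete specializations of braid group representations at Salem numbers \cite{Sch2}. This method does not give faithfulness.
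\item A standard way to prove that a group is linear over $\Z$ is to show that it is virtually special. Wu and Ye \cite{WY} proved that this property fails for braid groups in general.
\end{enumerate}

We solve the integrality problem for the convex cocompact subgroups of Farb and Mosher \cite{FM}. By \cite{Ham,KL}, these are the finitely generated subgroups of a mapping class group whose orbit maps to the curve graph are quasi-isometric embeddings.

\begin{theorem}\label{IntThm}
Let $S$ be a sphere with at least four punctures, or the closed surface of genus two. Every convex cocompact subgroup of $\Mod(S)$ is isomorphic to an undistorted subgroup of some $\GL_d(\Z)$. The same holds in every genus $g\ge2$ for convex cocompact subgroups contained in the hyperelliptic mapping class group.
\end{theorem}

This arithmetic statement comes from an estimate for real parameters. Let $n\ge3$ and let $\Delta\in B_n$ be the half twist. The group $G=B_n/\langle\Delta^2\rangle$ has finite index in the mapping class group of the sphere with $n+1$ punctures. The rescaled matrices
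\begin{equation}\label{Hat}
\widehat\rho(\sigma_m)=(tq^n)^{-1/N}\rho(\sigma_m)
\end{equation}
define a representation of $G$. Every braid $g$ can be written uniquely as $\Delta^k\lfloor g\rfloor$, where $\lfloor g\rfloor$ is positive and not divisible by $\Delta$. We write $\ell$ for the number of crossings of a positive braid, and we use the supremum norm on $\R^N$. Our main theorem is the following.

\begin{theorem}\label{MainThm}
Let $0<q<1$ and let $H\subset G$ be convex cocompact. There is $t_0>0$ such that, for every real $t\in(0,t_0)$, the representation $\widehat\rho$ is injective on $H$ and
\[
\|\widehat\rho(h)\|\ \ge\ t^{-\ell(\lfloor h\rfloor)/(2N)}
\qquad\text{for all }h\in H.
\]
\end{theorem}

Three comments are in order.
\begin{itemize}
\item Nothing is assumed about the isomorphism type of $H$. Theorem \ref{IntThm} is classical for virtually free groups, but Theorem \ref{MainThm} is not, since it concerns a prescribed representation of the whole group $G$.
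\item The estimate does not follow from the formal case by continuity. In higher rank, quasi-isometric embeddings need not survive small perturbations, as Guichard's example shows \cite[Appendix A]{GGKW}.
\item The number $t_0$ depends on $H$. \emph{We do not prove that $B_n$ itself is linear over $\Z$.} Section \ref{ExSec} shows where our hypothesis is used.
\end{itemize}

Our starting point is Jones's description of the Burau matrix of a positive braid by a ball moving at random along the strands \cite{Jon}. At $t=0$, Krammer's matrices describe two such walkers that are killed when they meet. Krammer studied which entries of these matrices vanish. We need to compare the sizes of the entries, uniformly in the length of the braid. This comparison allows the positive terms to absorb the negative terms that appear for $t>0$.

Section \ref{DefSec} collects the formulas and the results of \cite{Kra} that we use. Section \ref{TriSec} contains the triangle inequality. Both theorems are proved in Section \ref{ProofSec}, and Section \ref{ExSec} gives two examples.

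\section{Explicit formulas for the Lawrence--Krammer matrices}\label{DefSec}

We fix $n\ge3$ and $q\in(0,1)$, and put $\e=1-q$. A \emph{pair} is $a=(i,k)$ with $1\le i<k\le n$, often written $ik$. Vectors in $\R^N$ are functions on pairs. Inequalities between vectors are coordinatewise, $|x|$ is the supremum norm, and $\one$ is the vector all of whose coordinates are $1$.

\subsection{Positive braids}

Positive words are read from left to right. At the letter $\sigma_m$, the strand in position $m$ moves right and the strand in position $m+1$ moves left. If $w=uv$ with $u,v$ positive, then $u$ is a \emph{prefix} and $v$ a \emph{suffix} of the braid $w$.

A positive braid $\pi$ is \emph{simple} if any two strands cross at most once \cite{Gar}. We denote by $\Inv(\pi)$ the set of pairs of initial positions of strands that cross, and by $\Inv^*(\pi)$ the corresponding set of pairs of final positions.

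A set of pairs is \emph{closed} if it contains $ik$ whenever it contains $ij$ and $jk$. It is \emph{coclosed} if its complement is closed. The sets $\Inv(\pi)$ are exactly the sets with both properties. The transitive closure of a coclosed set $S$ is again coclosed, so it equals $\Inv(\pi_S)$ for a unique simple braid $\pi_S$.

\subsection{The two walkers}

We divide the $ik$ coordinate of \cite[Section 3]{Kra} by $q^k$. Then $x'=\rho(\sigma_m)x$ is given by
\begin{equation}\label{LK}
\begin{aligned}
x'_{m,k}&=x_{m+1,k},&\qquad x'_{m+1,k}&=q\,x_{m,k}+\e\,x_{m+1,k}&&(k>m+1),\\
x'_{i,m+1}&=x_{i,m},& x'_{i,m}&=q\,x_{i,m+1}+\e\,x_{i,m}&&(i<m).
\end{aligned}
\end{equation}
The coordinate $x'_{m,m+1}$ is $t$ times a linear form with coefficients in $\Z[q^{\pm1}]$, and the other coordinates do not change. By \cite[Lemma 3.2]{Kra},
\begin{equation}\label{Delta}
\rho(\Delta)=tq^nJ,\qquad (Jx)_{i,k}=x_{n+1-k,\,n+1-i}.
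\end{equation}

For a positive braid $w$, let $M_w$ be the value of $\rho(w)$ at $t=0$. Formulas \eqref{LK} describe two independent walkers.
\begin{itemize}
\item The \emph{left walker} follows its strand when the strand moves right. When the strand moves left, the walker follows it with probability $q$ and otherwise hops onto the other strand of the crossing.
\item The \emph{right walker} obeys the mirror rule.
\end{itemize}
The walkers are killed if they occupy the positions $m,m+1$ at a letter $\sigma_m$. The entry $M_w(a,b)$ is the probability that they survive and end at $b$, having started at $a$.

Let $w^*$ be the word $w$ written backwards. It follows from \eqref{LK} that
\begin{equation}\label{Rev}
q^{k-i}M_w(ik,i'k')=q^{k'-i'}M_{w^*}(i'k',ik).
\end{equation}

\subsection{Supports}

The next statement is the combinatorial core of \cite{Kra}.

\begin{lemma}\label{KraL}
Let $w$ be a positive braid.
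\begin{enumerate}
\item[(a)] Multiplication by $M_w$ preserves the class of nonnegative vectors with coclosed support. This holds for column vectors and for row vectors.
\item[(b)] A simple braid $\pi$ is a prefix of $w$ if and only if the rows of $M_w$ indexed by $\Inv(\pi)$ vanish.
\item[(c)] If $S$ is coclosed and the rows of $M_w$ indexed by $S$ vanish, then $\pi_S$ is a prefix of $w$.
\end{enumerate}
Parts {\rm(b)} and {\rm(c)} also hold for columns and suffixes, with $\Inv^*$ in place of $\Inv$.
\end{lemma}

\begin{proof}
Part (a) for column vectors and part (b) are contained in \cite[Lemmas 4.2--4.4]{Kra}. Applied to $\one$, part (a) shows that the zero rows of $M_w$ form a closed set, so (b) implies (c). The remaining statements follow from \eqref{Rev}.
\end{proof}

\begin{lemma}\label{SimpleL}
Let $\pi$ be simple, and let $i^*$ be the final position of the strand starting at $i$. If $M_\pi(ik,i'k')>0$, then $i^*\le i'<k'\le k^*$, the strand ending at $i'$ starts at a position $\le i$, and the strand ending at $k'$ starts at a position $\ge k$. If $i^*<k^*$, then $M_\pi(ik,i^*k^*)>0$.
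\end{lemma}

\begin{proof}
The left walker can only hop onto a strand that starts further left and ends further right than its current strand. The right walker behaves symmetrically. Both walkers may also follow their strands.
\end{proof}

The nonzero part of $M_\pi$ is therefore triangular and invertible. Thus $M_\pi y$ depends only on the coordinates of $y$ outside $\Inv^*(\pi)$, and it determines them.

\subsection{Chains and arcs}

A \emph{chain} for $a=ik$ is a sequence $i=k_0<\dots<k_r=k$ with $r\ge1$. Its \emph{links} are the pairs $(k_{s},k_{s+1})$. An \emph{arc} for $a$ is a set
\[
\Sigma=\{(u,v):\ i\le u<v\le k,\ u\in U,\ v\notin U\},
\qquad\text{where } i\in U\subset\{i,\dots,k-1\}.
\]
Every such arc contains $a$ and is both closed and coclosed.

\begin{lemma}\label{MinMax}
For every $y\in\R^N$ and every pair $a$,
\[
\overline y(a):=\max_{\text{\rm chains for }a}\ \min_{\text{\rm links }b}y(b)
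\ =\ \min_{\text{\rm arcs }\Sigma\text{ \rm for }a}\ \max_{b\in\Sigma}y(b).
\]
\end{lemma}

\begin{proof}
Every chain has a link in every arc, which gives one inequality. For the other, let $U$ be the set of points of $[i,k]$ that can be reached from $i$ along links on which $y>\overline y(a)$.
\end{proof}

\section{A triangle inequality for thick words}\label{TriSec}

A nonnegative vector has coclosed support if $y(ij)=y(jk)=0$ implies $y(ik)=0$. In this section we prove a quantitative form of Lemma \ref{KraL}(a).

\subsection{Thick words}

Let $\gamma_0$ be the round curve enclosing the first two punctures. For a braid $g$, let $d(g)$ be the distance from $\gamma_0$ to $g\gamma_0$ in the curve graph. The function $d$ is subadditive. Also $d(w^*)=d(w)$, since $w^*$ is the mirror image of $w^{-1}$.

\begin{definition}
A finite or infinite positive word is \emph{$\lambda$-thick} if every block $w$ of consecutive letters satisfies $d(w)\ge\ell(w)/\lambda-\lambda$.
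\end{definition}

The \emph{span} of a set of strands is the region between its leftmost and rightmost members. A \emph{visit} of another strand to the span includes the crossings by which it enters and leaves.

\begin{lemma}\label{Layer}
Let $Z$ be a set of strands of a positive word $w$, with $2\le|Z|<n$. Suppose that each visit to the span of $Z$ can be labelled ``front'' or ``back'' so that
\begin{enumerate}
\item[(i)] a front strand moves right whenever it crosses a strand of $Z$ or a back strand;
\item[(ii)] a back strand moves left whenever it crosses a strand of $Z$.
\end{enumerate}
Then $d(w)$ is bounded by a constant depending only on $n$.
\end{lemma}

\begin{proof}
Draw the braid with the strand moving right in front at every crossing. At each moment, consider the curve that encloses the punctures of $Z$, passing behind the front punctures and in front of the back punctures. By (i) and (ii), every letter carries this curve to the corresponding curve at the next moment. These curves are essential, and there are only finitely many of them.
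\end{proof}

\subsection{One walker and a wall}

Distinguish one strand and call it the \emph{wall}. Let $p$ be the current number of strands on its left. We call the letter $\sigma_{p+1}$ an \emph{arrival}, the letter $\sigma_p$ a \emph{departure}, and a letter $\sigma_j$ with $j<p$ \emph{inner}.

Start a left walker $L$ on the left of the wall. Some of the strands strictly between $L$ and the wall are \emph{marked}, according to the following rules.
\begin{itemize}
\item Initially no strand is marked, and a strand entering this region from the left is unmarked.
\item An arriving strand is marked.
\item A marked strand moving right marks the strand that it crosses.
\item A strand keeps its mark as long as it stays in the region.
\end{itemize}
A trajectory is \emph{clean} if, at every departure, the departing strand is strictly to the right of $L$ and unmarked. Let $r$ be the number of departures so far, and put
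\[
\mu=q^{-r}\,\PP(\text{clean}).
\]
Note that $q^r$ is the probability that a left walker started on the wall stays on it.

For $E\subset\{1,\dots,p\}$, let $\ev E$ be the event that the trajectory is clean and all positions in $E$ are strictly to the right of $L$ and unmarked.

\begin{lemma}\label{WallL}
Suppose that $L$ starts next to the wall. At all times, for $m\le p$ and $E\subset\{m+1,\dots,p\}$,
\begin{equation}\label{Key}
\e\,\PP\ev{E\cup\{m\}}\ \le\ q\,\PP\bigl(L=m,\ \ev E\bigr).
\end{equation}
The quantity $\mu$ is nonincreasing. At a departure it drops by at least $q^{-r}\,\PP(\text{\rm clean, $p$ is marked})$, computed just before that departure.
\end{lemma}

\begin{proof}
Adding $q\,\PP\ev{E\cup\{m\}}$ to both sides of \eqref{Key} gives
\begin{equation}\label{Key2}
\PP\ev{E\cup\{m\}}\le q\,\PP\ev E-q\,\PP\bigl(\ev E,\ m\text{ is marked}\bigr).
\end{equation}
The case $E=\emptyset$, $m=p$ yields the statements about $\mu$.

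We prove \eqref{Key} by induction on time. Initially its left-hand side is zero. After an arrival, either the left-hand side is zero or both sides are unchanged. A departure replaces $E$ by $E\cup\{p\}$.

Consider an inner letter $\sigma_j$, and write $\PP'$ for probabilities after it. If $j<m-1$, nothing changes. If $j>m$, then $L<j$ on both events. The new position $j+1$ is unmarked exactly when $j$ was, and the new position $j$ is unmarked exactly when both $j$ and $j+1$ were. So we obtain an old inequality for another set $E$.

If $j=m-1$, then
\begin{align*}
\PP'\ev{E\cup\{m\}}&=\PP\ev{E\cup\{m-1\}}+q\,\PP(L=m,\ev E),\\
\PP'(L=m,\ev E)&=\PP(L=m-1,\ev E)+\e\,\PP(L=m,\ev E),
\end{align*}
and we use \eqref{Key} for $m-1$.

If $j=m$, put $F=E\setminus\{m+1\}$. By \eqref{Key2} and \eqref{Key},
\begin{align*}
\e\,\PP'\ev{E\cup\{m\}}&=\e\,\PP\ev{F\cup\{m,m+1\}}\le\e q\,\PP\ev{F\cup\{m+1\}}\\
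&\le q^2\,\PP(L=m+1,\ev F)=q\,\PP'(L=m,\ev E).\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{Decay}
For all $\lambda,\eta>0$ there is $s_0$ such that $\mu\le\eta$ at the end of every $\lambda$-thick word of length at least $s_0$. This holds for every wall and every initial position of $L$.
\end{proposition}

\begin{proof}
We may assume that $L$ starts next to the wall. Indeed, we can prepend fewer than $n$ letters that bring it to the required position with probability at least $q^n$, and then increase $\lambda$. Suppose that the statement is false.

\smallskip
\noindent\emph{Step 1: a word with no loss.}
Since $\mu$ is monotone and lies in $[\eta,1]$, there are arbitrarily long time intervals on which its total drop is arbitrarily small. Shift these intervals to the origin and pass to a subsequence. We obtain an infinite $\lambda$-thick word $w$, a wall, and measures $\nu_s$ on the finite set of states, where a state consists of the position of $L$ and the marks. These measures evolve by the rules above, with a factor $q^{-1}$ at each departure. They satisfy \eqref{Key}, and their total mass is constant and positive. By Lemma \ref{WallL}, a departing strand is never marked in a state of positive mass.

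Let $X_s$ be the set of positions of $L$ in the states of positive mass. Put
\[
S_0=\{(i,m):\ i\in X_0,\ i<m\le p,\ m\notin X_0\}.
\]
At an inner letter, let $S_{s+1}$ consist of the pairs that the two walkers can reach from $S_s$. At an arrival, put $S_{s+1}=S_s\cup(X_s\times\{p+1\})$. At any other letter, put $S_{s+1}=S_s$.

For each $(i,m)\in S_s$ there is a state of positive mass in which $L=i$ and $m$ is marked. For $s=0$ this follows from \eqref{Key} with $E=\emptyset$. It persists because marks spread in the same way as a right walker moves. In particular, no pair of $S_s$ involves a departing strand.

The set $S_s\cup(X_s\times\{p+1\})$ is coclosed. This is clear for $s=0$. It is preserved by arrivals and departures by inspection, and by inner letters by Lemma \ref{KraL}(a). Hence $S_s$ is coclosed as well.

\smallskip
\noindent\emph{Step 2: a conjugate word.}
Put $\pi_s=\pi_{S_s}$. If $\sigma$ is the letter read between the times $s$ and $s+1$, put $u_s=\pi_s^{-1}\sigma\pi_{s+1}$.

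For an inner letter, the rows of $M_\sigma M_{\pi_{s+1}}$ indexed by $S_s$ vanish. By Lemma \ref{KraL}(c), $u_s$ is a positive word in inner letters. For an arrival, we have $\Inv(\pi_{s+1})=\Inv(\pi_s)\cup(X_s\times\{p+1\})$, because the left ends of the pairs in $S_s$ lie in $X_s$. Hence
\[
u_s=\sigma_{p+1}\sigma_p\cdots\sigma_k,\qquad k=p+1-|X_s|,
\]
and $\pi_s$ takes $X_s$ to $\{k,\dots,p\}$. We call this block a \emph{pass}. For any other letter, $u_s=\sigma$.

Up to bounded factors on both sides, every block of $\widetilde w=u_0u_1\cdots$ equals a block of $w$. So $\widetilde w$ is $\lambda'$-thick for some $\lambda'$.

\smallskip
\noindent\emph{Step 3: a maximum principle.}
Let $\widetilde\nu_s$ be obtained by moving the distribution of $L$ under $\nu_s$ through $\pi_s$. The transition matrix of one walker is the Burau matrix, so it depends only on the braid. Therefore $\widetilde\nu$ evolves along $\widetilde w$ as a left walker killed at the wall, with a factor $q^{-1}$ at each departure. Just before a pass, it is supported on $\{k,\dots,p\}$. Indeed, in $\pi_s$ the walker only hops onto strands that move right, and these start in $X_s$.

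Give the strand in position $m\le p$ the value $f=q^{m-p}\,\widetilde\nu(m)$. Departures and passes do not change these values, and an arriving strand has value $0$. At an inner crossing outside the passes, the strand moving left keeps its value $f_1$, while the value $f_2$ of the other strand becomes $qf_2+\e f_1$. Thus $\max f$ is nonincreasing. Its limit $F$ is positive, since the total mass is constant.

Count each pass as one move and every other letter as one move. Take a window of $T$ moves so late that $\max f\le F+\frac12(q\e)^TF$ throughout. At the end of the window, let $P$ consist of one strand with $f\ge F$. Now go backwards. Whenever a strand of $P$ moves right at an inner crossing outside the passes, add the other strand to $P$.

At each moment, the final value of the chosen strand is a convex combination of the values on $P$, with all weights at least $(q\e)^T$. Hence $f\ge F/2$ on $P$. It follows that a strand never belongs to $P$ at its arrival, and that every pass crosses all of $P$.

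The set $P$ changes fewer than $n$ times, so it is constant on an arbitrarily long block of $\widetilde w$ if $T$ is large. On this block apply Lemma \ref{Layer} to the set $Z$ formed by $P$ and the wall. The visits made during passes are labelled ``back'', and all others ``front''. If $|Z|=n$, use $Z=P$ instead. This contradicts the thickness of $\widetilde w$.
\end{proof}

\subsection{Two walkers}

\begin{proposition}\label{TriProp}
For every $\lambda$ there are $K\ge1$ and $\theta\in(0,1)$ with the following property. Let $w$ be $\lambda$-thick, let $i<j<k$, and let $j'$ be the final position of the strand starting at $j$. Then, for every pair $b=i'k'$,
\begin{equation}\label{Tri}
M_w(ik,b)\le K\bigl(M_w(ij,b)+M_w(jk,b)\bigr)
+K\theta^{\ell(w)}\min\bigl(M_w(ij,i'j'),\,M_w(jk,j'k')\bigr).
\end{equation}
The minimum is understood to be zero unless $i'<j'<k'$.
\end{proposition}

\begin{proof}
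Call $b$ \emph{exceptional} if $M_w(ik,b)>0$ and $M_w(ij,b)=M_w(jk,b)=0$. Suppose that $b$ is exceptional, and fix a surviving trajectory $(L,R)$ from $ik$ to $b$.

Consider the strip strictly between $L$ and $R$. Call a strand in the strip \emph{red} if a left walker started at $j$ can reach it without leaving the strip, and \emph{blue} if a right walker can. Call it \emph{violet} if it has both colours. A strand keeps its colours while it stays in the strip. Inside the strip, a red strand moving left makes the strand it crosses red, and a blue strand moving right makes the strand it crosses blue.

A blue strand cannot leave the strip on the right. Otherwise the right walker on it could merge with $R$ at that crossing, and we would have $M_w(ij,b)>0$. Similarly, a red strand cannot leave on the left. So violet strands stay in the strip until the end. This applies to the strand starting at $j$, which we take as the wall. In particular, the minimum in \eqref{Tri} is positive.

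A second violet strand can exist only during the last $T$ letters, where $T$ depends on $n$ and $\lambda$. To see this, note that the set of violet strands can only grow. While it is constant, the set of colourless strands in its span can only shrink. On a time interval where both sets are constant, let $Z$ be their union, and label the other strands in the span ``front'' if they are red and ``back'' if they are blue. A crossing forbidden in Lemma \ref{Layer} would change one of the two sets. By thickness, each such interval has bounded length, and there are at most $n^2$ of them.

Marked strands are blue, and a blue strand crossing the wall to the right becomes violet. Hence $L$ is clean up to the time $\ell(w)-T$. Let $W$ be the probability that a right walker goes from $k$ to $k'$ staying on the right of the wall, and let $r$ be the total number of departures. If $w$ is long, Proposition \ref{Decay} gives
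\[
M_w(ik,b)\le\eta\,q^{r-T}W\le\eta\,q^{-T}M_w(jk,j'k').
\]
The mirror argument gives the same bound with $M_w(ij,i'j')$. So there is $\Lambda$ such that, for $\ell(w)=\Lambda$ and exceptional $b$,
\begin{equation}\label{Block}
M_w(ik,b)\le\tfrac1{2n}\min\bigl(M_w(ij,i'j'),\,M_w(jk,j'k')\bigr).
\end{equation}

There are finitely many words of length at most $\Lambda$. For all of them, \eqref{Tri} holds with both coefficients replaced by one constant $C$, and the second term is needed only when $b$ is exceptional. Now let $w=w_1w_2$ with $\ell(w_1)=\Lambda$, and suppose that \eqref{Tri} holds for $w_2$ and all triples with coefficients $(\alpha,\beta)$. Split the sum
\[
M_w(ik,b)=\sum_c M_{w_1}(ik,c)\,M_{w_2}(c,b)
\]
according to whether $c$ is exceptional for $w_1$. For exceptional $c$, apply \eqref{Block} to the first factor and the hypothesis to the second. Since fewer than $n$ pairs $c$ share a given end, \eqref{Tri} holds for $w$ with coefficients $(C+\alpha/2,\ \beta/2)$. Induction on the length completes the proof.
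\end{proof}

\begin{corollary}\label{ChainCor}
For every $\lambda$ there is $C_0\ge1$ such that, for every $\lambda$-thick $w$ and every $z\ge0$,
\[
M_w\overline z\le C_0\bigl(M_wz+\theta^{\ell(w)}|M_wz|\,\one\bigr).
\]
\end{corollary}

\begin{proof}
Apply \eqref{Tri} to $w^*$ and use \eqref{Rev}. For every pair $a$ and all $i<j<k$, this gives
\[
M_w(a,ik)\le K'\bigl(M_w(a,ij)+M_w(a,jk)\bigr)+K'\theta^{\ell(w)}\max_{a'}M_w(a',ij).
\]
Given a pair $b$, choose a chain for $b$ with $z\ge\overline z(b)$ on all links. Use the last inequality to split off the links one at a time. Then multiply by $\overline z(b)$ and sum over $b$.
\end{proof}

\subsection{Plan of the proof}

We shall construct a compact set $\K$ of nonnegative vectors and show that the direction of $\rho(c)\one$ stays close to $\K$ for all positive braids $c$ near $H$. If this fails for arbitrarily small $t$, the shortest counterexamples produce a backward orbit of the matrices $M_{\sigma_m}$ along an infinite thick word. The triangle inequality forces such an orbit to lie in the cone over $\K$, which is a contradiction.

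\section{Proof of the main theorem}\label{ProofSec}

\subsection{The braids near $H$}

Give $G$ the right-invariant word metric defined by the generators $\sigma_m$. By Durham and Taylor \cite{DT}, a convex cocompact subgroup is stable. In particular, a quasi-geodesic with ends in $H$ stays within a distance of $H$ that is bounded in terms of its constants.

Call a positive braid \emph{reduced} if it is not divisible by $\Delta$. Given a positive word for $c$, write $c_s$ for the suffix obtained by deleting the first $s$ letters.

\begin{lemma}\label{GeoL}
There is $R_0$ such that, for every $R$, there is $\lambda$ with the following property. If $c$ is reduced and $\dist(c,H)\le R$, then every positive word for $c$ is $\lambda$-thick, and $\dist(c_s,H)\le R_0$ for $s\ge2NR$.
\end{lemma}

\begin{proof}
Every block $w$ of the word is reduced. Its Garside canonical length is thus at least $\ell(w)/N$, and canonical length is a lower bound for word length in $G$. Hence $\dist(c_s,c_{s'})\ge|s-s'|/N$.

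By stability, the path $(c_s)$ stays within a distance of $H$ bounded in terms of $R$. So every block is an element of $H$ up to bounded factors on both sides. Thickness follows, since $H$ embeds quasi-isometrically in the curve graph.

Choose $h\in H$ with $\dist(c,h)\le R$, and let $c_{s_0}$ be a point of the path closest to $h$. Then $s_0\le2NR$. A geodesic from $h$ to $c_{s_0}$, followed by the rest of the path, is a quasi-geodesic with multiplicative constant $2N+1$. Its ends $h$ and $1$ lie in $H$, so stability gives $R_0$.
\end{proof}

From now on, $R=R_0+3N$ and $\lambda$ is the corresponding constant. Let $\D$ be the set of all suffixes of reduced braids $c$ with $\dist(c,H)\le R$. It contains $\lfloor h\rfloor$ for every $h\in H$.

\subsection{The model set}

We say that a vector $y\ge0$ has property $T(A)$ if
\[
y(ik)\le A\bigl(y(ij)+y(jk)\bigr)\qquad\text{for all }i<j<k .
\]
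By \eqref{Tri}, a $\lambda$-thick word $w$ takes a vector with $T(A)$ to a vector with $T\bigl(K(1+nA\theta^{\ell(w)})\bigr)$. Put $A_0=K(1+n)$ and choose $\Lambda_0$ with $2A_0\theta^{\Lambda_0}\le1$. Then $M_w\one$ has $T(A_0)$ for every $\lambda$-thick $w$. Moreover, a $\lambda$-thick word of length $\Lambda_0$ improves $T(2A_0)$ to $T(A_0)$.

Let $\mathcal C_m$ be the convex cone generated by the vectors $M_v\one$, where $v$ is positive and $\ell(v)\le m\Lambda_0+N$. It is finitely generated, hence closed.

\begin{lemma}\label{SubL}
There is $\kappa\in(0,1)$ such that, for every $y$ with $T(A_0)$, some $g\in\mathcal C_0$ satisfies $\kappa y\le g\le y/2$.
\end{lemma}

\begin{proof}
Put $B=(2A_0)^n$. Every chain for $a$ has a link on which $y\ge y(a)/B$. Lemma \ref{MinMax}, applied to $-y$, gives an arc $\Sigma_a$ for $a$ on which $y\ge y(a)/B$. Let $\pi_a$ be the simple braid whose inversion set is the complement of $\Sigma_a$. The vector $M_{\pi_a}\one$ has support $\Sigma_a$ and is at most $\one$. So we may take $g=(2NB)^{-1}\sum_ay(a)M_{\pi_a}\one$.
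\end{proof}

\begin{definition}
The \emph{model set} $\K$ consists of the vectors $y\ge0$ with $|y|=1$ that have $T(A_0)$ and satisfy the following condition: for every $m$ there is $g\in\mathcal C_m$ with $0\le y-g\le(1-\kappa)^my$.
\end{definition}

The set $\K$ is compact and invariant under $J$. The first part of the next lemma uses Doeblin's classical subtraction argument.

\begin{lemma}\label{ModelL}
{\rm(a)} Let $\sigma_{m_1}\sigma_{m_2}\cdots$ be $\lambda$-thick, and let $y_0,y_1,\dots$ be nonzero vectors with $T(A_0)$ such that $y_{s-1}=M_{\sigma_{m_s}}y_s$. Suppose that the word is infinite, or that the last vector is $\one$. Then $y_0/|y_0|\in\K$.

{\rm(b)} If $\pi$ is simple and $y\in\K$ vanishes on $\Inv(\pi)$, then $y=M_\pi y'$ for some $y'\ge0$.
\end{lemma}

\begin{proof}
(a) Fix $m$. If the word has length less than $m\Lambda_0$, take $g=y_0$. Otherwise start from $y_{m\Lambda_0}$ and subtract the vector given by Lemma \ref{SubL}. The remainder has $T(2A_0)$. After applying $\Lambda_0$ letters, it has $T(A_0)$ again and is at most $(1-\kappa)y_{(m-1)\Lambda_0}$. Do this $m$ times. The images at time $0$ of the subtracted vectors lie in $\mathcal C_m$.

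(b) The approximations $g\le y$ vanish on $\Inv(\pi)$, and so does every generator $M_v\one$ that occurs in them. By Lemma \ref{KraL}(b), $\pi$ is a prefix of each such $v$. Hence $g$ lies in the closed cone $M_\pi(\R_{\ge0}^N)$. Now let $m\to\infty$.
\end{proof}

\subsection{Infinite words}

Call a vector $x\ne0$ \emph{good} if $\dist(x/|x|,\K)\le\delta$. Call a vector $y$ \emph{admissible} if $M_vy$ is zero or good for every positive $v$ with $\ell(v)\le2N$. We write $y=y^+-y^-$ for the decomposition into positive and negative parts. The next lemma fixes the number $\delta$.

\begin{lemma}\label{AdmL}
There are $\delta>0$ and $A_1$ such that every admissible $y$ satisfies
\[
y^-\le\frac1{4C_0}\,\overline{y^+}.
\]
If moreover $y\ge0$, then $y(ik)\le A_1\bigl(\overline y(ij)+\overline y(jk)\bigr)$ for all $i<j<k$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be an arc, and let $\pi$ be the simple braid for which $\Inv^*(\pi)$ is the complement of $\Sigma$. The map $y|_\Sigma\mapsto M_\pi y$ is injective, and its values vanish on $\Inv(\pi)$. By Lemma \ref{ModelL}(b), if $M_\pi y$ is a positive multiple of an element of $\K$, then $y|_\Sigma\ge0$. By compactness, for small $\delta$ every admissible $y$ satisfies
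\[
\max_\Sigma y^-\le\frac1{4C_0}\max_{b\in\Sigma}|y(b)| .
\]
The maximum on the right must then equal $\max_\Sigma y^+$. The first statement follows from Lemma \ref{MinMax}.

Now let $y\ge0$. Choose arcs $\Sigma_1$ for $ij$ and $\Sigma_2$ for $jk$ that realize $\overline y(ij)$ and $\overline y(jk)$, with defining sets $U_1$ and $U_2$. Choose a simple braid $u$ in which three consecutive strands $m,m+1,m+2$ end at $i,j,k$. We require the strands ending in $(U_1\cup U_2)\setminus\{i,j\}$ to start on their left, and the other strands ending between $i$ and $k$ to start on their right. By Lemma \ref{SimpleL}, the rows $(m,m+1)$ and $(m+1,m+2)$ of $M_u$ are supported on $\Sigma_1$ and $\Sigma_2$. The row $(m,m+2)$ has a positive entry at $ik$.

Let $u'$ be the simple braid in which all strands cross, except that the three strands ending at $m,m+1,m+2$ do not cross one another. By Lemma \ref{SimpleL}, $M_{u'u}y$ is supported on the three pairs of a consecutive triple. Its two short coordinates are at most $\overline y(ij)$ and $\overline y(jk)$, and its long coordinate is at least a constant times $y(ik)$. This vector is zero or good. If $(2A_0+1)\delta\le\frac12$, its long coordinate is therefore at most $2A_0$ times the sum of the short ones.
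\end{proof}

\begin{proposition}\label{InfProp}
Let $\sigma_{m_1}\sigma_{m_2}\cdots$ be an infinite $\lambda$-thick word. Let $y_0,y_1,\dots$ be nonzero real vectors such that $y_{s-1}=M_{\sigma_{m_s}}y_s$, and suppose that $y_s$ is admissible for all large $s$. Then $y_s/|y_s|\in\K$ for all $s$.
\end{proposition}

\begin{proof}
Let $w$ consist of the first $s$ letters, where $s$ is large, and put $z=M_wy_s^+$. By Lemma \ref{AdmL} and Corollary \ref{ChainCor},
\[
y_0=z-M_wy_s^-\ \ge\ \tfrac34z-\tfrac14\theta^s|z|\,\one .
\]
Hence $|z|\le2|y_0|$ and $y_0\ge-\frac12\theta^s|y_0|\,\one$. Letting $s\to\infty$, we get $y_0\ge0$. The same argument applies to every $y_s$.

Next, multiply \eqref{Tri} by $y_s(b)$ and sum over $b$. The second statement of Lemma \ref{AdmL} gives
\[
y_0(ik)\le K\bigl(y_0(ij)+y_0(jk)\bigr)+2nKA_1\theta^s\,|M_w\overline{y_s}| .
\]
By Corollary \ref{ChainCor}, $|M_w\overline{y_s}|\le2C_0|y_0|$. Letting $s\to\infty$, we see that $y_0$ has $T(K)$, and so does every $y_s$. It remains to apply Lemma \ref{ModelL}(a).
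\end{proof}

\subsection{Small positive $t$}

For a braid $g$, put $x(g)=\rho(g)\one$.

\begin{proposition}\label{RealProp}
There is $t_0\in(0,1)$ such that, for all $t\in(0,t_0)$ and all $c\in\D$, the following hold.
\begin{enumerate}
\item[(A)] The vector $x(c)$ is good.
\item[(B)] If $c\ne1$, then $c=\sigma_mc'$ for some $m$ and some positive $c'$ with $|x(c)|\ge t^{1/(2N)}|x(c')|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that there are counterexamples for a sequence of values of $t$ tending to $0$, and choose a shortest one for each value. Pass to an ultrapower. Then $t$ is a positive infinitesimal, $c$ violates (A) or (B), and all shorter elements of $\D$ satisfy both.

For positive elements of the ultrapower, write $\alpha\lesssim\beta$ if $\alpha/\beta$ is finite, $\alpha\asymp\beta$ if $\alpha\lesssim\beta\lesssim\alpha$, and $\alpha\ll\beta$ if $\alpha/\beta$ is infinitesimal. The \emph{size} of a braid $g$ is the $\asymp$-class of $|x(g)|$. Let $y(g)\in\R^N$ be the standard part of $x(g)/|x(g)|$.

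Let $w$ be a positive word of finite length, so that $\rho(w)=M_w+O(t)$. If $M_wy(g)\ne0$, then $wg$ has the same size as $g$, and $y(wg)$ is a positive multiple of $M_wy(g)$. Otherwise $|x(wg)|\ll|x(g)|$. In particular, deleting finitely many initial letters never decreases the size.

Suppose first that $\ell(c)$ is finite. Since $c$ is reduced, $M_c\one\ne0$ by Lemma \ref{KraL}(b). So all suffixes of $c$ have the size of $1$, which gives (B). Lemma \ref{ModelL}(a) gives (A). Therefore $\ell(c)$ is infinite.

Call a positive braid $c'$ \emph{nearby} if $c=wc'$ for a positive word $w$ of finite length. A \emph{ray} is a sequence $c_0,c_1,c_2,\dots$ of nearby braids, all of the same size, with $c_{s-1}=\sigma_{m_s}c_s$.

\smallskip
\noindent\emph{Step 1: on every ray, $y(c_s)\in\K$.}
The word $\sigma_{m_1}\sigma_{m_2}\cdots$ is $\lambda$-thick by Lemma \ref{GeoL}. Let $s$ be large and let $v$ be positive with $\ell(v)\le2N$. Then $\dist(c_s,H)\le R_0$, so $\dist(\lfloor vc_s\rfloor,H)\le R$. Thus $\lfloor vc_s\rfloor$ lies in $\D$, and it is shorter than $c$. By (A) and \eqref{Delta}, the vector $x(vc_s)$ is good. Hence $y(c_s)$ is admissible, and Proposition \ref{InfProp} applies to suitable positive multiples of the vectors $y(c_s)$.

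\smallskip
\noindent\emph{Step 2: the sizes of nearby braids fall into at most $N$ classes modulo powers of $t$.}
For nearby $c'$, the number $|x(c')|$ lies in the span over $\R(t)$ of the $N$ coordinates of $x(c)$. Numbers belonging to distinct classes are linearly independent over $\R(t)$, since one term of any nontrivial relation would dominate all the others. This proves the claim.

The ratio of two such sizes is bounded by a power of $t^{-1}$. Consequently, only finitely many sizes of nearby braids lie between two given ones.

\smallskip
\noindent\emph{Step 3: a ray exists.}
Delete the first letter of a word for $c$, and then apply (B) repeatedly. We obtain nearby braids with
\[
|x(c_s)|\lesssim|x(c_{s+1})|\le t^{-1/(2N)}|x(c_s)| .
\]
If the size increased $N$ times, we would have $N+1$ distinct sizes whose ratios are all $\lesssim t^{-1/2}$. This contradicts Step 2. So the sequence is eventually a ray.

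\smallskip
\noindent\emph{Step 4: some ray starts at $c$.}
Let $(c_s)$ be a ray with $|x(c)|\ll|x(c_0)|$, and write $c=w_sc_s$. Then $M_{w_s}y(c_s)=0$. By Step 1, $y(c_s)$ is nonnegative and its support is coclosed. Let $\pi_s$ be the simple braid for which $\Inv^*(\pi_s)$ is the transitive closure of this support.

By Lemma \ref{KraL}, $\pi_s$ is a suffix of $w_s$ and $M_{\pi_s}y(c_s)=0$. The latter equality shows in the same way that $\pi_{s+1}$ is a suffix of $\pi_s\sigma_{m_{s+1}}$. Therefore the braids $c'_s=\pi_sc_s$ are nearby, each is a suffix of the preceding one, and
\[
|x(c)|\lesssim|x(c'_s)|\ll|x(c_0)| .
\]
Their sizes are nondecreasing, so they are eventually constant by Step 2. Also $\ell(c)-\ell(c_s')\to\infty$. After inserting the intermediate suffixes, we obtain a ray of strictly smaller size.

By Step 2, finitely many repetitions lead to a ray with the size of $c$. The suffixes between $c$ and the start of this ray have that size too, so the ray extends back to $c$.

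\smallskip
The first step of a ray starting at $c$ gives (B), and Step 1 gives (A). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Let $h\in H$ and $c=\lfloor h\rfloor$. The set $\D$ is closed under taking suffixes, so (B) gives $|x(c)|\ge t^{\ell(c)/(2N)}$. By \eqref{Hat} and \eqref{Delta}, we have $\widehat\rho(\Delta)=J$. Hence
\[
|\widehat\rho(h)\one|=(tq^n)^{-\ell(c)/N}|x(c)|\ge t^{-\ell(c)/(2N)} .
\]
If $\widehat\rho(h)$ is the identity, then $c=1$, and $h$ equals $1$ or $\Delta$ in $G$. Since $J$ is not the identity, $h=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IntThm}]
Suppose first that $H\subset G$. Take $q=(\sqrt5-1)/2$, which is a unit of $\Z[q]$. Take $t=q^k$, where $k$ is large and $N$ divides $k+n$. Then $\widehat\rho$ takes values in
\[
\GL_N(\Z[q])\subset\GL_{n(n-1)}(\Z).
\]
The word length of $h$ in $G$ is at most $\ell(\lfloor h\rfloor)+N$, and $H$ is undistorted in $G$. By Theorem \ref{MainThm}, $H$ embeds, and the norm of the image of $h$ grows exponentially with the word length of $h$ in $H$. Hence the image is undistorted.

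Faithfulness and exponential growth of norms are preserved by induction from a subgroup of finite index. This settles the case of punctured spheres.

By \cite{BH}, the hyperelliptic mapping class group of genus $g$ maps onto the mapping class group of the sphere with $2g+2$ punctures, with kernel of order two. For $g=2$ it is the whole mapping class group. A convex cocompact subgroup of it has a torsion-free subgroup of finite index, and this subgroup maps injectively. Lifting curves to the double cover is coarsely Lipschitz and coarsely equivariant, so the image is again convex cocompact. The previous case applies.
\end{proof}

\section{Two examples}\label{ExSec}

\subsection{Three strands}

In the coordinates $(x_{12},x_{13},x_{23})$, we have
\begin{align*}
\rho(\sigma_1)x&=\bigl(tq^2(x_{12}-\e x_{13}),\ \ x_{23},\ \ qx_{13}+\e x_{23}\bigr),\\
\rho(\sigma_2)x&=\bigl(qx_{13}+\e x_{12},\ \ x_{12},\ \ tq^2(x_{23}-\e x_{13})\bigr).
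\end{align*}
For $t>0$, these maps do not preserve the positive orthant. At $t=0$, each of them takes every nonnegative vector to a vector with $T(1/\e)$. In this case the triangle inequality is restored by a single letter.

\subsection{A word that is not thick}

Let $n=4$ and $w=(\sigma_1\sigma_2\sigma_3^2\sigma_2\sigma_1)^k$, so that the first strand goes $k$ times around the other three. Start both walkers on these three strands. A walker that hops onto the first strand is carried to the other walker and killed. Therefore
\[
M_w(24,24)=M_w(23,23)=M_w(34,34)=q^{2k},
\qquad
M_w(23,24)=M_w(34,24)=0 .
\]
So \eqref{Tri} fails for this word when $k$ is large, whatever $K$ and $\theta<1$ may be. An error in the coordinate $x_{24}$ is transported along $w$ without being damped. To extend Theorem \ref{MainThm} to the whole group $G$, one would have to control such errors along arbitrarily long words that preserve a curve. We have not done this.

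\end{document}
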